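\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,array}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\veca}{{\vec a}}
\newcommand{\vece}{{\vec e}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\emb}{\mathcal{E}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\hooksymp}{\overset{s}{\hookrightarrow}}
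\newcommand{\NI}{\noindent}

\title{Complete intersections and stabilized ellipsoid embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the product of a smooth Calabi--Yau complete intersection with a plane contains symplectic balls of every size. For Fano complete intersections of any fixed multidegree, we compute the stabilized ellipsoid embedding function on an explicit set of ellipsoids whose measure tends to one as the dimension grows. On this set the only obstruction comes from lines. For the round $2n$-ball, the answer on such a set is the $n$th Ekeland--Hofer capacity. The embeddings are assembled from toric degenerations indexed by the collisions of particles on a circle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Prelude}\label{subsec:prelude}

Regard a point $P=(P_1,\dots,P_m)\in\R^m$ as a configuration of $m+1$ particles on the circle $\T=\R/\Z$, located at $0,P_1,\dots,P_m$. The configurations in which no two particles coincide form a disjoint union of open simplices, called {\bf alcoves}. The particles cut the circle into $m+1$ arcs. On a given alcove the lengths $y_0,\dots,y_m$ of these arcs are integral affine functions of $P$, which we call the {\bf gaps}. The gaps sum to $1$, and any $m$ of them are integral affine coordinates on $\R^m$.

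\begin{example}
Let $P=(\tfrac15+s,\tfrac12+3s)$. As $s$ increases the particles pass through one another, and the gaps change as follows:
\begin{center}
\begin{tabular}{c|c|c|c}
$s\in$ & $(0,1/6)$ & $(1/6,7/20)$ & $(7/20,1/2)$\\ \hline
$y_0$ & $P_1$ & $P_2-1$ & $P_1$\\
$y_1$ & $P_2-P_1$ & $P_1-P_2+1$ & $P_2-P_1-1$\\
$y_2$ & $1-P_2$ & $1-P_1$ & $2-P_2$
\end{tabular}
\end{center}
\end{example}

However far $P$ travels, the linear parts of the gaps stay in a finite set. So a thin tube around a line in $\R^m$ looks thin in every alcove it visits. Yet if the line is irrational, the product of this tube with $\T^m$ contains arbitrarily large symplectic balls. We will combine these two facts, using the gaps as moment coordinates on a projective variety.

\subsection{Setup and motivation}

Throughout, $Y\subset\CP^{n+q}$ is a smooth complete intersection of complex dimension $n\geq1$ and degrees $e_1,\dots,e_q$. We allow $q=0$. It carries the Fubini--Study form, normalized so that lines have area $1$, and up to symplectomorphism it depends only on $n$ and the degrees. Its {\bf index} is
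\[
\iota:=n+q+1-\sum_{j=1}^q e_j .
\]
Thus $Y$ is Calabi--Yau if $\iota=0$ and Fano if $\iota\geq1$.

For $\veca\in\R_{>0}^n$ put $E(\veca)=\{\sum_i\pi|z_i|^2/a_i\leq1\}\subset\C^n$, and put $B^{2n}(R)=E(R,\dots,R)$. Let $c_k(\veca)$ be the $k$th smallest element of the multiset $\{ja_i : j\geq1,\ 1\leq i\leq n\}$, with $c_0:=0$. This is the $k$th Ekeland--Hofer capacity of $E(\veca)$ \cite{EH}. Fix $N\geq1$. The {\bf stabilized ellipsoid embedding function} of a symplectic manifold $M^{2n}$ is
\[
\emb^N_M(\veca):=\inf\{R>0 : E(\veca/R)\times\C^N\hooksymp M\times\C^N\}.
\]

\subsubsection{Motivation from the ellipsoidal superpotential}

For closed $M$ and $A\in H_2(M)$, Mikhalkin and Siegel \cite{MS} study a count of rational curves $\mathbf{T}^\veca_{M,A}$. When it is nonzero it gives the bound
\begin{equation}\label{eq:T}
\emb^N_M(\veca)\geq c_{c_1(A)-1}(\veca)/\omega(A).
\end{equation}
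They ask whether these bounds determine $\emb^N_M$. A positive answer requires the construction of embeddings, which is the subject of this paper.

Much is known for $n=2$. Guth \cite{Gu} discovered that stabilization creates new embeddings. His construction was made sharp by Hind and Kerman \cite{HK} and adapted to ellipsoids by Hind \cite{Hi}. Following \cite{CGH} and other work, McDuff and Siegel \cite{McS} computed $\emb^N_M$ for the four-ball, for $\CP^2$, and for several other del Pezzo surfaces. The problem for $B^{2n}$ is posed in \cite{Si}, and a lower bound in terms of the Lagrangian capacity is given in \cite{Fa}.

\subsubsection{Motivation from nonsqueezing}

Gromov's argument \cite{Gr} bounds the size of a ball in $M\times\C$ whenever $M$ is symplectically uniruled. Is uniruledness the only reason for such a bound? For a torus there is no bound, by a trick of Polterovich which unwraps the fundamental group (see \cite{Gu}). A Calabi--Yau complete intersection of dimension $n\geq2$ is not uniruled, but it is simply connected. Moreover, large balls in $Y\times\C$ cannot be holomorphically embedded, since the fiber through the center has bounded volume.

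There are strong flexibility results for unstabilized packings of tori and hyperk\"ahler manifolds \cite{EV}, and of balls in dimension at least six \cite{OAI}. They do not address this question, in which the ball is far larger than $Y$.

\subsection{Main results}

\subsubsection{Calabi--Yau targets}

\begin{thmlet}\label{thm:A}
Let $Y$ be a smooth Calabi--Yau complete intersection, of any dimension $n$. Then for every $R>0$ there is a symplectic embedding
\[
B^{2n}(R)\times\C\hooksymp Y\times\C .
\]
In particular, $\emb^N_Y$ vanishes identically for every $N\geq1$.
\end{thmlet}

\NI For example, nonsqueezing fails completely for the quintic threefold times a plane. Since \eqref{eq:T} requires $c_1(A)\geq2$, the superpotential gives no obstruction here. So Theorem~\ref{thm:A} answers the question of \cite{MS} affirmatively for these manifolds and all ellipsoids.

\subsubsection{Fano targets}

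We write $\{x\}$ for the fractional part of $x$.

\begin{thmlet}\label{thm:B}
Let $Y$ be a smooth Fano complete intersection of index $\iota$, and let $N\geq1$. Then
\[
c_{\iota-1}(\veca)\leq\emb^N_Y(\veca)\leq c_\iota(\veca)
\]
for all $\veca$. Put $w_i:=c_{\iota-1}(\veca)/a_i$, and suppose that for some $i\neq j$ we have
\begin{equation}\label{eq:pair}
w_i\geq1,\qquad w_j\geq1,\qquad \{w_i\}+\{w_j\}\geq1.
\end{equation}
Then $\emb^N_Y(\veca)=c_{\iota-1}(\veca)$.
\end{thmlet}

\NI The lower bound is \eqref{eq:T} for the class of a line. Thus under \eqref{eq:pair} the superpotential of this one class gives the full answer.

\subsubsection{The ball, and typical ellipsoids}

Let $B$ denote the interior of $B^{2n}(1)$.

\begin{thmlet}\label{thm:C}
Let $N\geq1$.
\begin{enumerate}
\item[(a)] Put $w_i:=c_n(\veca)/a_i$. Suppose that \eqref{eq:pair} holds for some $i\neq j$, and that $1\leq w_l<2$ for a third index $l$. Then $\emb^N_B(\veca)=c_n(\veca)$.
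\item[(b)] Choose $(1/a_1,\dots,1/a_n)$ uniformly at random from the standard simplex, and fix $e_1,\dots,e_q$. With probability tending to $1$ as $n\to\infty$, we have $\emb^N_B(\veca)=c_n(\veca)$ and $\emb^N_Y(\veca)=c_{\iota-1}(\veca)$.
\end{enumerate}
\end{thmlet}

\begin{example}
For $\veca=(6,10,15,S)$ with $S\geq15$ we have $c_4(\veca)=15$ and $(w_1,w_2,w_3)=(\tfrac52,\tfrac32,1)$. So $E(6,10,15,S)\times\C$ embeds into $B^8(R)\times\C$ if $R>15$, and not if $R<15$.
\end{example}

\subsubsection{The underlying construction}

All of our upper bounds come from the following statement, in which $x_i=\pi|z_i|^2$. Theorem~\ref{thm:A} is the case $k=0$ of part (a).

\begin{thmlet}\label{thm:D}
Let $Y$ have index $\iota\geq0$, and let $k\in\Z_{\geq0}^n$. Let $X\subset\C^n$ be one of the following domains:
\begin{enumerate}
\item[(a)] $X=\{\sum_ik_ix_i<1\}$, where $\sum_ik_i=\iota$;
\item[(b)] $X=\{\sum_ik_ix_i+\min(x_1,x_2)<1\}$, where $\sum_ik_i=\iota-1$ and $k_1,k_2\geq1$.
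\end{enumerate}
Then every compact subset of $X$ has a neighborhood $X'$ with $X'\times\C\hooksymp Y\times\C$.
\end{thmlet}

The proof starts by placing the unbounded directions of $X$ over a thin tube as in \S\ref{subsec:prelude}. Each alcove met by the tube gives a toric chart on a degeneration of $Y$. Each collision of particles gives another degeneration, which links two consecutive charts. The charts glue to an immersion into $Y$, and the extra copy of $\C$ pulls its sheets apart. The proofs use no virtual techniques. We do not treat complete intersections of general type, and for Fano targets we do not find the exact value for every ellipsoid; see \S\ref{subsec:open}.

\section{Chains of embeddings}\label{sec:chains}

In this section we reduce the construction of a stabilized embedding to a gluing problem along an interval. We then recall how to fit a large ball over a thin tube.

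\subsection{Separating sheets}

Fix $r,m\geq0$ with $r+m=n$, and put $\calM:=\C^r\times T^*\T^m$. The standard action of $\T^n$ has moment map $(h,p)\in\R_{\geq0}^r\times\R^m$, where $h_i=\pi|z_i|^2$. We describe invariant subsets of $\calM$ by conditions on $(h,p)$.

An {\bf embedding} of a compact set $K\subset\calM$ will mean the germ of a symplectic embedding of a neighborhood of $K$. The {\bf class} of an embedding $K\to Y$ is its orbit under postcomposition by symplectomorphisms of $Y$. Classes can be restricted to compact subsets.

\begin{definition}
Let $K\subset\calM$ be compact and invariant. A {\bf chain} for $K$ consists of:
\begin{itemize}
\item a cover of $K$ by invariant relatively open sets $U_1,\dots,U_J$, called {\bf links}, such that $\overline U_a\cap\overline U_b=\varnothing$ whenever $|a-b|>1$;
\item a class of embeddings $\overline U_a\to Y$ for each $a$, such that consecutive classes agree on $\overline U_a\cap\overline U_{a+1}$.
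\end{itemize}
\end{definition}

The next lemma is a form of the lifting step in symplectic folding (compare \cite{Sch,Gu,Hi}).

\begin{lemma}\label{lem:chain}
If $K$ has a chain, then $\Int(K)\times\C\hooksymp Y\times\C$.
\end{lemma}

\begin{proof}
Choose representatives $f_1,f_2,\dots$ of the classes one at a time, so that $f_{a+1}=f_a$ near $\overline U_a\cap\overline U_{a+1}$. They glue to a symplectic immersion $f:\Int(K)\to Y$ which is injective on each link.

Let $(\rho_a)$ be an invariant partition of unity on $\Int(K)$ subordinate to the links, and put $\phi:=\sum_aa\rho_a$. If $|\phi(v)-a|<1$ then $v\in U_a$. Hence any two points whose values of $\phi$ differ by less than $1$ lie in a common link.

The Hamiltonian flow $\Phi^y$ of $\phi$ preserves every torus orbit, so it is complete. Identify $\C$ symplectically with the strip $(0,1)\times\R$, and consider
\[
\Int(K)\times(0,1)\times\R\to Y\times\R^2,\qquad (v,x,y)\mapsto\big(f(\Phi^y(v)),\,x+\phi(v),\,y\big).
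\]
With the appropriate sign convention for $\Phi^y$, this is the time-one map of the Hamiltonian $\pm y\phi$ followed by $f\times\mathrm{id}$. So it is symplectic. If $(v,x,y)$ and $(v',x',y')$ have the same image, then $y=y'$ and $|\phi(v)-\phi(v')|<1$. Thus $\Phi^y(v)$ and $\Phi^y(v')$ lie in a common link, and they have the same image under $f$. It follows that $v=v'$ and $x=x'$.
\end{proof}

\subsection{Thin tubes}

For $m\geq1$, fix a unit vector $\xi\in\R^m$ with rationally independent coordinates. Put
\[
\Pi(\ell,\delta):=\{\lambda\xi+v : |\lambda|\leq\ell,\ v\perp\xi,\ |v|\leq\delta\}.
\]
The following is a version of Polterovich's trick \cite{Gu}.

\begin{lemma}\label{lem:needle}
For all $R,\delta>0$ there is an $\ell$ such that $B^{2m}(R)$ embeds into the interior of $\{p\in\Pi(\ell,\delta)\}\subset T^*\T^m$.
\end{lemma}

\begin{proof}
Work in $T^*\R^m$, with coordinates $(p,\vartheta)$. Shrink the component of $p$ orthogonal to $\xi$ until it has length less than $\delta$ on the ball, expanding the corresponding component of $\vartheta$. The image then lies in $\{|\vartheta|\leq\rho\}$ for some $\rho$. By rational independence,
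\[
\eta:=\min\{|\langle\xi,\nu\rangle| : \nu\in\Z^m,\ 0<|\nu|\leq2\rho\}>0 .
\]
Now shrink $\langle\xi,\vartheta\rangle$ until it has absolute value less than $\eta/2$, expanding $\langle\xi,p\rangle$. No two points of the resulting ellipsoid differ by a translation of $\vartheta$ by a nonzero element of $\Z^m$, so it embeds in $T^*\T^m$.
\end{proof}

\section{Charts from singular complete intersections}\label{sec:charts}

In this section we produce classes of embeddings into $Y$ from monomial parametrizations of its degenerations. In \S\ref{subsec:transport} we pass from singular varieties to $Y$ by parallel transport, as in \cite{Ru,HaK}. We introduce monomial charts in \S\ref{subsec:monomial}, and in \S\ref{subsec:frames} we attach such charts to alcoves.

\subsection{Parallel transport}\label{subsec:transport}

Let $z_v$, for $v\in V$, be the $n+q+1$ homogeneous coordinates on $\CP^{n+q}$. Give them weight $1$. For each subset $S\subset V$ with $|S|\geq2$, introduce a further variable $Z_S$ of weight $|S|$. Let $\calP$ be the weighted projective space on all of these variables. We give it the K\"ahler form $\Omega$ obtained by symplectic reduction at level $1$. It is smooth on the open set $\calP^\circ$ where some $z_v$ is nonzero. The locus where every $Z_S$ vanishes is $\CP^{n+q}$ with its Fubini--Study form.

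A {\bf system} is a tuple $G$ of weighted homogeneous polynomials, with one of degree $e_j$ for each $j$ and one of degree $|S|$ for each $S$. Let $Y_G\subset\calP$ be its zero set. Let $Y_G^\reg\subset Y_G\cap\calP^\circ$ be the set where the differentials of the polynomials are independent. Call $G$ {\bf good} if $Y_G=Y_G^\reg$. The good systems form a Zariski open subset of a complex vector space. This subset is nonempty, since the equations of $Y$ together with the $Z_S$ form a good system with zero set $Y$.

A smooth path of embeddings $f_t:K\to Y_{G_t}^\reg$ is {\bf exact} if the closed one-form $f_t^*\big(\Omega(\partial_tf_t,\cdot)\big)$ is exact near $K$ for every $t$.

\begin{lemma}\label{lem:transport}
One can assign to each embedding $f:K\to Y_G^\reg$ a class $[f]$ of embeddings $K\to Y$, so that $[f]$ is compatible with restriction and constant along exact paths.
\end{lemma}

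\begin{proof}
The union of the $Y_G^\reg$ submerges onto the space of systems, and $\Omega$ is nondegenerate on the fibers. The $\Omega$-orthogonal complements of the fibers define a connection. Its parallel transport is symplectic, and it produces exact paths. Over the connected set of good systems the transport is complete. So each good $Y_G$ is symplectomorphic to $Y$, and this defines $[f]$ when $G$ is good.

Given an exact path over good systems, trivialize the family along it by parallel transport. We obtain an exact isotopy of $K$ in a fixed fiber, and this extends to an ambient Hamiltonian isotopy. So the class is constant along such a path.

Next, suppose that we transport an exact path $f_t$ along a smooth family of short paths of systems, indexed by $t$. The result is again exact. This follows from Stokes' theorem, because $\Omega$ is closed and vanishes on the cylinders that loops in $K$ sweep out under parallel transport.

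Now let $G$ be arbitrary. By compactness, $f$ can be transported radially to every $G'$ in a small ball around $G$, giving embeddings $f_{G'}$. Any path in this family is exact, and the good systems in the ball form a connected set. Hence $[f_{G'}]$ is the same for all good $G'$, and we take this to be $[f]$. Finally, let $(G_t,f_t)$ be any exact path. The systems which are not good have real codimension at least two, so for a small generic $G^*$ all of the $G_t+G^*$ are good. Transporting $f_t$ to $G_t+G^*$ shows that $[f_t]$ is constant.
\end{proof}

\subsection{Monomial charts}\label{subsec:monomial}

Put $\calU:=\C^r\times(\C^*)^m$ and $\Lambda:=\Z^r\times\Z^m\times\Z$. We call the last coordinate on $\Lambda$ the {\bf degree}, and we identify the moment value $(h,p)$ with $(h,p,1)\in\Lambda\otimes\R$. An element $a\in\Lambda$ whose first $r$ entries are nonnegative defines a monomial $\zeta^a$ on $\calU$, in which the degree plays no role.

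\begin{definition}
A {\bf monomial chart} consists of a system $G$ and a holomorphic embedding $\calU\to Y_G^\reg$, under which each variable $v$ of $\calP$ is either zero or of the form $\gamma_v\zeta^{a_v}$. Here $\gamma_v>0$, and the degree of $a_v\in\Lambda$ is the weight of $v$.

Let $Q$ be the convex hull of the points $a_v/\deg a_v$, taken over the nonzero variables. The {\bf domain} of the chart is the interior of $Q$ relative to $\R_{\geq0}^r\times\R^m$, or the corresponding subset of $\calM$.
\end{definition}

\begin{lemma}\label{lem:monomial}
A monomial chart determines a class of embeddings into $Y$ of each compact invariant subset $K$ of its domain. Suppose that the chart varies smoothly with fixed exponents $a_v$, where we allow some of the $\gamma_v$ to become zero. If $K$ remains in the domain, then this class is constant.
\end{lemma}

\begin{proof}
The pullback of $\Omega$ to $\calU$ has a K\"ahler potential depending only on the $|\zeta_i|$. Its moment map is $\mu=\sum_vx_va_v$, where $x_v$ is $\pi$ times the squared modulus of the variable $v$ on the level set which defines $\calP$. On each stratum $\{\zeta_i=0\text{ exactly for }i\in I\}$, the map $\mu$ identifies the orbit space with the relative interior of the face $Q\cap\{h_i=0,\ i\in I\}$; see \cite[\S4.2]{Fu}. So the action-angle coordinates $(\mu,\arg\zeta)$ identify the domain of the chart with an open subset of $\calU$. This gives $f:K\to Y_G^\reg$, and we take the class $[f]$.

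In a family, $f_t$ is smooth in $t$ by the implicit function theorem, and it is defined over a fixed convex set of moment values. The first homology of the corresponding subset of $\calM$ is generated by orbits of circle subgroups. All of the $f_t$ are equivariant for one torus action on $\calP$. So the period of $f_t^*(\Omega(\partial_tf_t,\cdot))$ on such an orbit is, up to sign, the $t$-derivative of a moment value. This is zero, and Lemma~\ref{lem:transport} applies.
\end{proof}

\subsection{Frames}\label{subsec:frames}

Fix positive integers $k_1,\dots,k_r$ with sum $\iota$, which we call the {\bf sizes}. Extend the notation by putting $k_{r+j}:=e_j$ and $h_{r+j}:=0$ for $1\leq j\leq q$. We refer to $1,\dots,r+q$ as {\bf labels}, and we call the last $q$ of them {\bf frozen}. Put
\[
g:=1-\sum_{i=1}^rk_ih_i,\qquad P:=p/g\quad\text{where }g>0 .
\]
Note that $\sum_{i=1}^{r+q}(k_i-1)=m+1$, which is the number of gaps of an alcove in $\R^m$. If $m=0$ there is a single alcove, with the single gap $y_0=1$.

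\begin{definition}
A {\bf frame} on an alcove consists of a label $\lambda(l)$ for each gap $y_l$, with each label $i$ used $k_i-1$ times, together with a bijection between the variables $z_v$ and the $n+q+1$ functions
\begin{equation}\label{eq:frame}
h_i\quad(1\leq i\leq r+q),\qquad\qquad h_{\lambda(l)}+g\,y_l(P)\quad(0\leq l\leq m).
\end{equation}
The $i$th {\bf block} consists of the {\bf apex variable} corresponding to $h_i$ and the {\bf gap variables} with label $i$.
\end{definition}

The functions \eqref{eq:frame} are integral affine in $(h,p)$, and they sum to $1$. After discarding the $q$ zero functions, they form a basis of the dual of $\Lambda$. Let $(a_v)$ be the dual basis; each $a_v$ has degree $1$. Set $z_v=\zeta^{a_v}$ for these $n+1$ variables, and set the frozen apex variables and all $Z_S$ equal to zero.

This is a monomial chart for the system which consists of all the $Z_S$ and, for each frozen label, the product of the variables in its block. Indeed, each such product has exactly one vanishing factor on the image. The domain of the chart is the set where the functions $h_{\lambda(l)}+gy_l$ are positive. In particular it contains every point with $g>0$ for which $P$ lies in the alcove.

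\section{Collisions}\label{sec:collisions}

We now connect frames on different alcoves. In \S\ref{subsec:collision} we handle one collision, which may involve many particles. Such multiple collisions cannot be avoided, because the tube has positive thickness. In \S\ref{subsec:ray} we put the collisions together to form a chain.

\subsection{Passing through a collision}\label{subsec:collision}

Take a frame on an alcove $\Delta$. Declare a nonempty proper subset of the gaps to be {\bf small}, and the others {\bf big}. The small gaps form runs of consecutive arcs of the circle. For a small gap $j$, let $b(j)$ and $b'(j)$ be the two big gaps bordering its run; these may coincide. Let $\mu_{bj}\in\{0,1,2\}$ be the number of times that $b$ occurs among $b(j),b'(j)$.

Reversing the order of the particles in every run leads to an alcove $\Delta'$ whose gaps are
\begin{equation}\label{eq:newgaps}
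-y_j\quad(j\text{ small}),\qquad\qquad y_b+\sum_j\mu_{bj}y_j\quad(b\text{ big}).
\end{equation}
For each label, fix an ordering $j_1,\dots,j_s$ of the small gaps with that label.

\begin{lemma}\label{lem:collision}
Let $\eta>0$, and let $K\subset\{g>0\}$ be a compact invariant set on which $|y_j|<\eta$ for all small $j$ and $y_b>4m\eta$ for all big $b$. Then there are a class of embeddings $K\to Y$ and a frame on $\Delta'$ with the following properties.
\begin{enumerate}
\item[(a)] The class agrees with that of the given frame on any compact invariant subset of $K$ where $0<y_{j_1}<\dots<y_{j_s}$ for every label.
\item[(b)] The class agrees with that of the new frame on any compact invariant subset of $K$ where $y_j<0$ for all small $j$.
\end{enumerate}
\end{lemma}

\NI For a single small gap, this is the algebraic counterpart of a nodal trade \cite{Sy}. The two-parameter families below are of the type which relates mutations to deformations in \cite{Il}.

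\begin{proof}
We give the formulas for one block containing $s\geq1$ small gaps, and apply them to all such blocks simultaneously. Variables and equations which are not mentioned stay as in the given frame. In particular, the big gap variables $z_b$ are never changed.

Let $z_0$ be the apex variable of the block, and let $z_1,\dots,z_s$ be the variables of the gaps $j_1,\dots,j_s$. Let $\zeta_0,\dots,\zeta_s$ be their values in the given frame. These are monomials on $\calU$, except that $\zeta_0=0$ if the block is frozen. The monomials $\zeta_1,\dots,\zeta_s$ are nowhere zero. Put
\[
\Xi_l:=\zeta_l\zeta_{l+1}\cdots\zeta_s,\qquad M_l:=z_{b(j_l)}z_{b'(j_l)} .
\]
For $0\leq l<s$, let $Z_l$ be the variable $Z_S$ with $S=\{z_l,\dots,z_s\}$. Put $Z_s:=z_s$ and $Z_{s+1}:=1$. For $1\leq l\leq s$, replace the equation $Z_{l-1}$ of the system by
\[
E_l:=\tau Z_{l-1}-\sigma z_{l-1}Z_l+\epsilon M_lZ_{l+1},
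\]
which has the same weighted degree. Here $\tau,\sigma,\epsilon$ are parameters. If the block is frozen, let $F'$ be the product of its variables, and let $F$ be obtained from $F'$ by replacing $z_0\cdots z_s$ with $Z_0$. We use $F$ as the equation of the block unless stated otherwise.

\medskip\NI\emph{Step 1: the collision chart.}
Take $(\tau,\sigma,\epsilon)=(0,1,1)$, and put
\[
z_{l-1}=M_l/\zeta_l\quad(1\leq l\leq s),\qquad Z_l=\Xi_l\quad(0\leq l\leq s).
\]
The equations hold. They are regular along the image, since $E_l$ can be solved for $z_{l-1}$ and $F$ for $Z_0$. The $\zeta_l$ can be recovered from the $Z_l$. So this is a monomial chart, and we claim that its domain contains $K$.

Write $a(\cdot)$ for exponents in this chart, $h$ for the function $h_i$ of the block, and $x_b:=h_{\lambda(b)}+gy_b$. In the basis of exponents of the given frame, the point $(h,p,1)$ has the coefficients \eqref{eq:frame}. Hence for any real $\kappa$ it equals
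\begin{equation}\label{eq:decomp}
\sum_{\text{blocks}}\Big(h\,a(Z_0)+g\kappa\,a(Z_1)+\sum_{l=1}^sg(\kappa-y_{j_l})\,a(z_{l-1})\Big)+\sum_{b\text{ big}}\Big(x_b-\sum_j\mu_{bj}\,g(\kappa-y_j)\Big)a(z_b).
\end{equation}
Here the term $h\,a(Z_0)$ is absent for a frozen block, and a block without small gaps contributes only $h$ times the exponent of its apex variable. Take $\kappa=\eta$. There are at most $m$ small gaps, so all of the coefficients are nonnegative on a neighborhood of $K$. This proves the claim. We give $K$ the class of this chart.

\medskip\NI\emph{Step 2: four paths of charts.}
For $t\in[0,1]$ consider the following, where $1\leq l\leq s$ in the column for $z_{l-1}$ and $0\leq l\leq s$ in the column for $Z_l$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
 & (\tau,\sigma,\epsilon) & z_{l-1} & Z_l\\ \hline
\text{I} & (0,1,1-t) & (1-t)M_l/\zeta_l & \Xi_l\\
\text{II} & (t,1-t,0) & t\,\zeta_{l-1} & (1-t)^{s-l}\,\Xi_l\\
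\text{III} & (0,1,1-t) & M_l/\zeta_l & \Xi_0\ \text{ if }l=0,\qquad(1-t)^{s-l+1}\,\Xi_l\ \text{ if }l\geq1\\
\text{IV} & (t,1-t,0) & M_l/\zeta_l & t^l(1-t)^{s-l}\,\Xi_0/(z_0\cdots z_{l-1})
\end{array}
\]
In each row, substitution shows that the $E_l$ vanish. For a frozen block, $F$ and $F'$ vanish as well. Paths I and III begin at the collision chart. Path II begins where I ends, and path IV begins where III ends.

The equations $E_l$ are regular along every image. On path I they can be solved for the $z_{l-1}$. On path III they can be solved successively for $Z_s,\dots,Z_1$. On paths II and IV with $t>0$ they can be solved for $Z_0,\dots,Z_{s-1}$.

For a frozen block, $F$ is independent of the $E_l$ along the image on paths I and III, and for $t<1$ on paths II and IV. The equation $F'$ is independent of them for $t>0$ on paths II and IV. At $t=1/2$ on these two paths we have $F\equiv F'$ modulo the $E_l$. So we may pause there and interpolate linearly from $F$ to $F'$, without changing the variety or its regular locus, and then continue with $F'$. All four paths therefore consist of monomial charts, with fixed exponents along each path.

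\medskip\NI\emph{Step 3: proof of} (a).
Path II ends at the given frame. Along paths I and II, the monomials $\Xi_l$ occur as variables except at the very end. The contribution of one block to $(h,p,1)$, apart from its big gaps, is
\[
h\,a(Z_0)+gy_{j_1}\,a(Z_1)+g(y_{j_2}-y_{j_1})\,a(Z_2)+\dots+g(y_{j_s}-y_{j_{s-1}})\,a(Z_s).
\]
So a set as in (a) lies in the domain of every chart on these paths, including the final frame. Now apply Lemma~\ref{lem:monomial}.

\medskip\NI\emph{Step 4: proof of} (b).
Path IV ends at the chart with $z_{l-1}=M_l/\zeta_l$ and $z_s=\Xi_0/(z_0\cdots z_{s-1})$, in which all $Z_S$ vanish. Take $\kappa=0$ in \eqref{eq:decomp}, and substitute $a(z_0)+\dots+a(z_s)$ for $a(Z_0)$, now using the exponents of this last chart. We find that the coefficients of $(h,p,1)$ with respect to these exponents are
\[
h\ \text{ for }z_s,\qquad h-gy_{j_l}\ \text{ for }z_{l-1},\qquad x_b+g\sum_j\mu_{bj}y_j\ \text{ for }z_b .
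\]
By \eqref{eq:newgaps}, this chart is a frame on $\Delta'$, with $z_s$ as the new apex variable.

The monomials $\Xi_0$ and $M_l/\zeta_l$ occur as variables along paths III and IV, except at the very end. So \eqref{eq:decomp} with $\kappa=0$ shows that a set as in (b) lies in the domain of every chart on these paths. It also lies in the domain of the new frame. Apply Lemma~\ref{lem:monomial} again.
\end{proof}

\subsection{Following a ray}\label{subsec:ray}

\begin{prop}\label{prop:ray}
Let $m\geq1$, let $\xi\in\R^m$ be a unit vector with rationally independent coordinates, and let $P^*$ lie in an alcove $\Delta$. There is a $\delta>0$ such that the following holds for any sizes, any frame on $\Delta$, and any unit vector $\xi'$ with $|\xi'-\xi|\leq\delta$.

Let $K\subset\{g>0\}$ be a compact invariant set on which $P$ is within distance $\delta$ of the ray $P^*+\R_{\geq0}\,\xi'$. Then $K$ has a chain whose first link carries the class of the given frame. The points of $K$ with $|P-P^*|\leq\delta$ lie in the closure of no other link.
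\end{prop}

\NI The essential point is that $\delta$ does not depend on how far $K$ extends along the ray.

\begin{proof}
Move the particles along $\gamma(s):=P^*+s\xi'$. Putting $\xi'_0:=0$, the pair of particles $\{a,b\}$ has relative speed $|\xi'_a-\xi'_b|$. By rational independence there is a $c>0$ such that, for all $\xi'$ near $\xi$, these speeds lie in $[c,2]$ and differ from one another by at least $c$. We may also assume that the gaps of $P^*$ are at least $c$.

The distance between two particles at time $s$ is their relative speed times the distance from $s$ to their nearest collision time. In particular there are no collision times with $|s|<c/2$. An interval of length less than $1/2$ contains at most $H:=\binom{m+1}2$ collision times. Let $\theta>0$ be small in terms of $c$ and $m$, and take $\delta\leq\theta^{2H+2}$. Implied constants below depend only on $c$ and $m$.

\medskip\NI\emph{Step 1: clusters.}
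An {\bf $i$-cluster} is a maximal set of collision times in which consecutive elements differ by less than $\theta^{2i}$. A $1$-cluster has at most $H$ elements. Start with the $1$-clusters, and split any $i$-cluster which is not an $(i+1)$-cluster into $(i+1)$-clusters. Each splitting decreases the number of elements. So we arrive at a partition of the collision times into sets $C$, each with a level $1\leq i\leq H$, such that:
\begin{itemize}
\item $C$ has diameter at most $H\theta^{2i+2}$;
\item $C$ is at distance at least $\theta^{2i}$ from all other collision times.
\end{itemize}
For each $C$ choose $t\in C$, and put $\eta:=\theta^{2i+1}$. Call $(t-2\eta,t+2\eta)$ the {\bf window} of $C$. The windows have disjoint closures, and they stay away from $s=0$.

Cover $\R_{\geq0}$ by the windows and by the components of the complement of $\bigcup_C[t-\eta,t+\eta]$. For a point of $K$, let $\gamma(s)$ be the point of the ray nearest to $P$. The links will be the preimages of the intervals of this cover under $s$.

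\medskip\NI\emph{Step 2: between the clusters.}
On the closure of a complementary interval, any two particles of $\gamma(s)$ are at distance at least $c\theta^{2H+1}/2$. Since $\delta$ is much smaller than this, $P$ stays in a single alcove on the closure of the corresponding link. So any frame on that alcove gives a class on this link.

\medskip\NI\emph{Step 3: crossing a window.}
Suppose that we have a frame on the alcove preceding $C$. On the closed window, a pair of particles which collides in $C$ is at distance $O(\eta)$. Any other pair is at distance at least $c\theta^{2i}/2$, which is much larger. So the colliding particles form groups of consecutive particles, and the order of each group is reversed during the window. Call the gaps inside the groups small. The alcove following $C$ is then the alcove $\Delta'$ of \S\ref{subsec:collision}.

On the closure of the link of this window, the big gaps of $P$ are at least $c\theta^{2i}/4$. The small gaps satisfy
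\begin{equation}\label{eq:small}
y_j(P)=v_j(t-s)+O(\theta\eta),
\end{equation}
where $v_j\in[c,2]$ is the relative speed of the two particles bounding the gap. Hence Lemma~\ref{lem:collision} applies to this link, with $5\eta$ in place of $\eta$. We order the small gaps with each label by increasing $v_j$.

On the overlap with the preceding link we have $\eta\leq t-s\leq2\eta$. The $v_j$ differ by at least $c$, so \eqref{eq:small} gives the inequalities in Lemma~\ref{lem:collision}(a). On the overlap with the following link we have $\eta\leq s-t\leq2\eta$, and \eqref{eq:small} gives those in Lemma~\ref{lem:collision}(b). We obtain a class on the link of the window and a frame on the next alcove, and the classes agree on both overlaps.

Starting from the given frame and proceeding inductively, we cover $K$ after finitely many steps.
\end{proof}

\section{Construction of the embeddings}\label{sec:construction}

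In this section we prove Theorem~\ref{thm:D}. In case (b), the domain $X$ is a union of two domains of type (a). We shear it so that it passes from one to the other inside a single alcove.

\subsection{Two sets of sizes}\label{subsec:two}

Order the coordinates so that $k_1,\dots,k_r$ are positive and the other $k_i$ vanish, and put $m:=n-r$. In case (b) define
\[
g_+:=1-\sum_{i=1}^rk_ih_i-h_1,\qquad g_-:=1-\sum_{i=1}^rk_ih_i-h_2,\qquad u:=h_2-h_1 .
\]
So $g_+$ is the function of \S\ref{subsec:frames} for the sizes $(k_1+1,k_2,k_3,\dots)$, and $g_-$ is the function for the sizes $(k_1,k_2+1,k_3,\dots)$. In case (a) put $g_+=g_-:=1-\sum_ik_ih_i$ and $u:=0$. In both cases $g_+-g_-=u$. In this section we write $g:=\max(g_+,g_-)$, so that
\[
X=\{g>0\}\subset\C^r\times\C^m .
\]

If $m\geq1$, fix $\xi$ as in Proposition~\ref{prop:ray}, and fix a point $P^*=s^*\xi$ lying in an alcove $\Delta$. If $m=0$, let $\Delta$ be the unique alcove. Choose a frame on $\Delta$ for $g_-$.

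In case (b), some gap $y_l$ has the label $2$, since $k_2+1\geq2$. Let $\nu\in\Z^m$ be the vertex of $\Delta$ with $y_l(\nu)=1$. In case (a) put $\nu:=0$. Define
\[
P_-:=p/g_-,\qquad P_+:=(p+u\nu)/g_+ .
\]
Note that $(h,p+u\nu)$ is another set of integral moment coordinates on $\calM$. In case (b) we have $g_+y_{l'}(P_+)=g_-y_{l'}(P_-)$ for $l'\neq l$, while
\[
h_1+g_+y_l(P_+)=h_1+u+g_-y_l(P_-)=h_2+g_-y_l(P_-).
\]
So changing the label of $y_l$ from $2$ to $1$ gives a frame for $g_+$ with the same functions \eqref{eq:frame}. The frozen blocks are unaffected. Thus in both cases \emph{a single monomial chart is a frame on $\Delta$ for both $(g_-,P_-)$ and $(g_+,P_+)$.}

If $m=0$, the domain of this chart contains $\{g_->0\}\cup\{g_+>0\}=X$, which proves Theorem~\ref{thm:D}. From now on we assume $m\geq1$.

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Let $\delta$ be small enough for Proposition~\ref{prop:ray} to apply at $P^*$ in both of the directions $\pm\xi$. Let $K_0\subset X$ be compact. Choose $g_0,A>0$ so that $g>g_0$ and $|u|<Ag$ on $K_0$.

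By Lemma~\ref{lem:needle} there is an $\ell$ such that, with $\Pi:=\Pi(\ell,\delta/2)$, the projection of $K_0$ to $\C^m$ embeds into the interior of $\{p\in g_0\Pi\}\subset T^*\T^m$. Let $L$ be large, and let $\vece\in\Z^m$ be a lattice point nearest to $L\xi$. Apply the toric automorphism of $\calM$ given by $p\mapsto p+u\vece$. Since $\Pi$ is star-shaped, this embeds $K_0$ into the interior of the compact invariant set
\[
K:=\{g\geq g_0,\quad|u|\leq Ag,\quad p-u\vece\in g\Pi\}.
\]
By Lemma~\ref{lem:chain}, it suffices to find a chain for $K$.

On $K$ put $U:=u/g$ and $P:=p/g$. Then $P=\bar P+U\vece$ with $\bar P\in\Pi$ and $|U|\leq A$. Cut $K$ into the two pieces
\[
K_\pm:=K\cap\{\pm(\langle\xi,P\rangle-s^*)\geq0\}.
\]
In the following estimates $L\to\infty$, and everything else is fixed.

On $K_+$ we have $U\geq-O(1/L)$, because $\bar P$ is bounded and $\langle\xi,\vece\rangle=L+O(1)$. Where $U\geq0$ we have $g_+=g$. Where $U<0$ we have $g_+=g(1-O(1/L))$, and $P$ is bounded. So $g_+>0$ on $K_+$, and
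\[
P_+=\bar P+U(\vece+\nu)+O(1/L).
\]
Put $\xi_+:=(\vece+\nu)/|\vece+\nu|$, so that $\xi_+=\xi+O(1/L)$. Then $P_+$ is within $\delta/2+O(1/L)$ of the line $\R\xi_+$, and this line passes within $O(1/L)$ of $P^*$. The position of $P_+$ along the line is
\[
\langle\xi_+,P_+\rangle=\langle\xi,P\rangle+O(|U|)+O(1/L).
\]
This is at least $s^*-o(1)$ if $U\leq L^{-1/2}$, and it tends to infinity uniformly on the set where $U>L^{-1/2}$.

Hence for large $L$, the point $P_+$ is within $\delta$ of the ray $P^*+\R_{\geq0}\,\xi_+$ throughout $K_+$. On the cut $K_+\cap K_-$ we have $|U|=O(1/L)$, so there $P_+$ is within $\delta$ of $P^*$. The same argument, with $\nu$ replaced by $0$, applies to $P_-$ on $K_-$ and the ray from $P^*$ in the direction $-\vece/|\vece|$.

Proposition~\ref{prop:ray} now gives chains for $K_+$ and for $K_-$. By \S\ref{subsec:two}, we may start both of them from the same monomial chart. In each chain the cut meets the closure of the first link only. Merge the two first links into one, with the class of this chart. Listing the remaining links of $K_-$ in reverse order, then the merged link, and then the remaining links of $K_+$, we obtain a chain for $K$.
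\end{proof}

\section{Derivation of the embedding functions}\label{sec:derivation}

It remains to prove the lower bounds and to pass from projective space to the ball. Both follow from one suspension lemma, which we prove in \S\ref{subsec:suspension}. We deduce Theorems~\ref{thm:B} and~\ref{thm:C} in \S\ref{subsec:values}.

\subsection{Suspension}\label{subsec:suspension}

The following is a stabilized version of constructions of Buse--Hind \cite{BH} and Opshtein \cite{Op}.

\begin{lemma}\label{lem:suspension}
Let $Y\subset Y'$ be smooth complete intersections, with $Y$ cut out of $Y'$ by one equation of degree $e$. If $E(\veca)\times\C^N\hooksymp Y\times\C^N$, then for every $\lambda<1$ we have
\[
E(\lambda\veca,\lambda/e)\times\C^N\hooksymp(Y'\setminus Y)\times\C^N .
\]
\end{lemma}

\begin{proof}
By Biran's decomposition theorem \cite[Thm.~1.A]{Bi}, $Y'$ contains the standard symplectic disk bundle over $Y$ with fibers of area $1/e$. After removing the zero section, this says that $Y'\setminus Y$ contains $((0,1)\times\mathcal C,d(t\beta))$. Here $\mathcal C\to Y$ is a circle bundle, and $\beta$ is a connection form with period $1/e$ on the fibers and curvature the symplectic form of $Y$.

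Let $\alpha$ denote the radial Liouville form on a complex vector space. Rescaling $\C^N$ by $\sqrt t$ identifies $(0,1)\times\mathcal C\times\C^N$ with the same manifold equipped with $d(t(\beta+\alpha))$. The form $\beta+\alpha$ is a connection over $Y\times\C^N$ whose curvature is the product symplectic form. Its pullback to the contractible space $E(\veca)\times\C^N$ is therefore isomorphic to $d\vartheta/e+\alpha$, where $\vartheta\in\T$.

Now rescale $E(\veca)\times\C^N$ by $\sqrt t$, and put $x_0:=(1-t)/e$. We obtain a symplectic embedding of
\[
\Big\{0<x_0<\tfrac1e,\quad ex_0+\sum_ix_i/a_i\leq1\Big\}\times\C^N\subset\C^{n+1}\times\C^N .
\]
For any $\epsilon>0$, a disk in $\C$ has an area-preserving embedding $\psi$ into $\C\setminus\{0\}$ with $\pi|\psi(z)|^2\leq\pi|z|^2+\epsilon$ \cite[\S3.1]{Sch}. Applying this in the $x_0$ factor embeds $E(\lambda\veca,\lambda/e)$ into the set in braces.
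\end{proof}

\subsection{Exact values}\label{subsec:values}

We use the following consequence of \cite{EH} and the extension after restriction principle \cite{Sch}: if one ellipsoid embeds symplectically into another, then each $c_k$ of the first is at most $c_k$ of the second. Adding long axes to both sides, we see that for $\vec b\in\R_{>0}^d$,
\begin{equation}\label{eq:EH}
E(\vec b)\times\C^N\hooksymp B^{2d}(1)\times\C^N\quad\Longrightarrow\quad c_d(\vec b)\leq1 .
\end{equation}
Note also that $c_k(\veca)\leq R$ if and only if $\sum_i\lfloor R/a_i\rfloor\geq k$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $E(\veca/R)\times\C^N\hooksymp Y\times\C^N$. We may take the equations of $Y$ to be general. Dropping them one at a time gives a flag of smooth complete intersections from $Y$ up to $\CP^{n+q}$, and we extend it by the inclusion $\CP^{n+q}\subset\CP^{n+q+1}$. The complement of this last hyperplane is the open ball of capacity $1$. Apply Lemma~\ref{lem:suspension} at each of the $q+1$ steps. Using \eqref{eq:EH} and letting $\lambda\to1$, we get
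\[
c_{n+q+1}(\veca/R,\,1/e_1,\dots,1/e_q,\,1)\leq1 .
\]
This says that $\sum_i\lfloor R/a_i\rfloor+\sum_je_j+1\geq n+q+1$, that is, $R\geq c_{\iota-1}(\veca)$.

For the upper bound, choose nonnegative integers $k_i\leq c_\iota(\veca)/a_i$ with sum $\iota$. If $R>c_\iota(\veca)$, then $E(\veca/R)$ is a compact subset of the domain in Theorem~\ref{thm:D}(a).

Finally, assume \eqref{eq:pair}, say with $\{i,j\}=\{1,2\}$. Put $k_l:=\lfloor w_l\rfloor$ for all $l$, so that $\sum_lk_l\geq\iota-1$. If this sum is at least $\iota$, then $c_\iota(\veca)=c_{\iota-1}(\veca)$ and we are done. Otherwise it equals $\iota-1$, and by \eqref{eq:pair} we have $k_1,k_2\geq1$ and
\[
\sum_lk_lx_l+\min(x_1,x_2)\leq\sum_lw_lx_l\qquad\text{for }x\in\R_{\geq0}^n .
\]
So for $R>c_{\iota-1}(\veca)$, the ellipsoid $E(\veca/R)$ is a compact subset of the domain in Theorem~\ref{thm:D}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
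(a) The lower bound is \eqref{eq:EH}. For the upper bound, let $\veca'$ be $\veca$ with $a_l$ deleted, and let $R>c_n(\veca)$. Since $\lfloor w_l\rfloor=1$, the remaining integer parts sum to at least $n-1$, and the pair $i,j$ still satisfies \eqref{eq:pair}. The index of $\CP^{n-1}$ is $n$. So Theorem~\ref{thm:D} applies exactly as in the previous proof, and it gives
\[
E(\veca'/R')\times\C^N\hooksymp\CP^{n-1}\times\C^N\qquad\text{for all }R'>c_n(\veca).
\]
Choose $R'$ with $c_n(\veca)<R'<R$, and apply Lemma~\ref{lem:suspension} to $\CP^{n-1}\subset\CP^n$ with $\lambda=R'/R$. This embeds $E(\veca'/R,R'/R)\times\C^N$ into $B\times\C^N$. Since $a_l\leq c_n(\veca)<R'$, this domain contains $E(\veca/R)\times\C^N$, up to the order of the coordinates.

(b) The statement is invariant under scaling, so we may take the $b_i:=1/a_i$ to be independent standard exponential random variables. For each $R$, the average $\frac1n\sum_i\lfloor Rb_i\rfloor$ converges in probability to $1/(\exp(1/R)-1)$. This function is strictly increasing, and it equals $1$ at $R^*:=1/\log2$. Since $\iota/n\to1$, both $c_n(\veca)$ and $c_{\iota-1}(\veca)$ converge to $R^*$ in probability.

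With probability tending to $1$, at least three of the numbers $R^*b_i$ lie in $(1.6,1.9)$. The corresponding $w_i$ then lie in $[\frac32,2)$, for either definition of $w_i$. So part (a) and Theorem~\ref{thm:B} both apply.
\end{proof}

\begin{rmk}
In this random model $(a_1\cdots a_n)^{1/n}$ converges to $\exp(\gamma)\approx1.78$, where $\gamma$ is Euler's constant, while $R^*\approx1.44$. So the typical embeddings in Theorem~\ref{thm:C} beat the volume bound for the unstabilized problem by a definite factor in every direction.
\end{rmk}

\subsection{The remaining cases}\label{subsec:open}

Our construction does not apply when $\iota<0$. The frozen equations would then have to contain some gap variables more than once, and Lemma~\ref{lem:collision} cannot cross such a gap. We do not know whether Theorem~\ref{thm:A} holds for every complete intersection of general type.

For Fano $Y$, the equality $\emb^N_Y=c_{\iota-1}$ does not hold for all ellipsoids. For $\CP^2$, the value $c_3$ is approached by very long ellipsoids \cite{HK}. In general, curves of degree $d$ can obstruct an embedding of $E(1/w_1,\dots,1/w_n)$ through \eqref{eq:T} only when $\sum_i\lfloor dw_i\rfloor<\iota d-1$. This suggests the following, which we have not proved.

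\begin{conjecture}
Let $Y$ be a smooth Fano complete intersection of index $\iota$, and let $N\geq1$. Suppose that $w\in\R_{>0}^n$ satisfies $\sum_iw_i>\iota$ and
\[
\sum_i\lfloor dw_i\rfloor\geq\iota d-1\qquad\text{for all }d\in\Z_{\geq1}.
\]
Then $\emb^N_Y(1/w_1,\dots,1/w_n)\leq1$.
\end{conjecture}

\NI Theorem~\ref{thm:D} proves this when $\sum_i\lfloor w_i\rfloor\geq\iota$, and when some pair satisfies \eqref{eq:pair}. A test case beyond our method is $w=(\frac12,\frac13,\frac15)$ for the quartic threefold.

\end{document}
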